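\documentclass{amsart}
\usepackage{amssymb,latexsym}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\D{{\mathbb D}}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}
\def\fp{{\mathfrak p}}\def\fm{{\mathfrak m}}
\def\cT{{\mathcal T}}\def\git{/\!\!/}\def\oL{\overline L}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\ssu}{SS}

\begin{document}
\title[Singular supports and induction]
{Singular supports and induction of perverse sheaves on representations of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every simple equivariant perverse sheaf on a representation of a connected reductive group is shown to occur in a complex induced from a stack whose dimension is that of the affine quotient of its singular support. For nilpotent singular support, this gives a generalized Springer theory valid for all representations. Its cuspidal objects live where the representation and the group have equal dimension, and they are clean local systems on single orbits.
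\end{abstract}

\maketitle

\section{Introduction}

Lusztig's canonical basis consists of the simple perverse sheaves on the representation spaces of a quiver which are obtained by induction from a point \cite{L2}. The bar automorphism acts on them by Verdier duality, and their singular supports lie in the nilpotent part of the preprojective variety. For Dynkin quivers, P.~Caldero and M.~Reineke \cite{CR} recovered the bar automorphism from this variety by means of the twisted projection $(M,N)\mapsto M+N^*$. Lusztig conjectured that, for every quiver without loops, the condition on singular supports characterizes the basis itself (see \cite{He}).

Induction and singular supports make sense for any representation $V$ of a connected complex reductive group $G$. The preprojective variety becomes the zero fibre of the moment map on $T^*V$. In this generality, points no longer suffice as a source of induction, as the cuspidal sheaves on the adjoint representation show. One is led to ask what the singular support of an equivariant sheaf says about the space from which it is induced.

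This paper gives an answer for all $G$, all $V$ and all simple equivariant perverse sheaves $A$. It is shown (Theorem \ref{main}) that $A$ occurs in a complex induced from the fixed space $V^Z$ of a torus $Z\subset G$, with centralizer $L$, such that
$$\dim V^Z-\dim L/Z=\dim\,\ssu(A)\git G.$$

The central case, treated in section 4, is that of nilpotent singular support, where the right hand side is zero. There are finitely many such sheaves, and they fall into mutually orthogonal series, each induced from a cuspidal sheaf (Theorem \ref{springer}). A cuspidal sheaf has nilpotent singular support exactly when the representation and the group have the same dimension (Corollary \ref{numerical}). It is then a clean local system on one orbit (Proposition \ref{clean}). The general case is reduced to the nilpotent one in section 5, by a slice construction in the cotangent bundle.

The main tool, developed in section 3, is a duality (Theorem \ref{duality}). Modulo induced complexes, the normalized Fourier transform acts on sheaves with nilpotent singular support as the shift by $\dim V-\dim G$. Since it also preserves perversity, all these sheaves arise by induction unless this number vanishes. The proof uses a Hermitian version of the twisted projection of \cite{CR}.

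Several special cases are known, and no novelty is claimed for them. For the adjoint representation, see Lusztig \cite{L1}, I.~Mirkovi\'c \cite{Mi} and S.~Gunningham \cite{Gu}; for nilpotent orbits in cyclically graded Lie algebras, see Lusztig and Z.~Yun \cite{LY}. Lusztig's conjecture, which follows from Corollary \ref{connected}, was proved for affine quivers by L.~Hennecart \cite{He}. It was deduced in general from an unpublished result of Baranovsky and Ginzburg by B.~Webster (see \cite{He}), and another proof is put forward in \cite{FLX}. For arbitrary $(G,V)$, Webster \cite{We} studied the sheaves induced from a point, under additional geometric hypotheses.

The complex used in section 3 is modelled on those of P.~Deligne and Lusztig \cite{DL} and of M.~Van den Bergh \cite{VdB}. A link between such a duality and the Fourier transform was found for graded Hecke algebras by S.~Evens and Mirkovi\'c \cite{EM}. The idea of playing two homological shifts against each other is due to R.~Bezrukavnikov and I.~Losev \cite{BeLo}.

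\section{Induction, restriction and singular supports}

\subsection{}
Let $G$ be a connected complex reductive group of dimension $g$, with Lie algebra $\fg$. Let $V$ be a representation of dimension $n$, not necessarily faithful. We fix a maximal compact subgroup $K$ and set $\fp=\sqrt{-1}\,\Lie K$, a real vector space of dimension $g$. Set $W=T^*V=V\times V^*$, and let $\mu:W\to\fg^*$ be the moment map.

An element $a\in\fp$ acts on $V$ with real eigenvalues. We write $V^a$ for its kernel, and $V_a^+$, $V_a^-$, $V_a^{\geq}$, $V_a^{\leq}$ for the sums of the eigenspaces of the indicated signs. The same notation is used for $W$.

Let $(\,,\,)$ be the real part of a $K$-invariant Hermitian inner product on $V$. In sections 2 to 4, it is used to identify $V^*$ antilinearly with $V$. Then $a\in\fp$ acts on $W=V\times V$ by the self-adjoint operator $(x,\xi)\mapsto(ax,-a\xi)$. In particular,
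$$W_a^+=V_a^+\times V_a^-,\qquad W_a^{\leq}=V_a^{\leq}\times V_a^{\geq}.$$

The \emph{nilpotent variety} $\Lambda$ is the intersection of $\mu^{-1}(0)$ with the nullcone of $W$. By the Hilbert--Mumford criterion, this nullcone is the union of the spaces $W_a^+$ for $a\in\fp$.

\begin{lemma}\label{lambda}
The variety $\Lambda$ has the following properties:
\begin{itemize}
\item[(i)] it is stable under rescaling $x$ and $\xi$ separately, and under exchanging them,
\item[(ii)] it is isotropic,
\item[(iii)] if $(x,\xi)\in\Lambda$, $c>0$, and $(a\xi,\xi)=c\,(ax,x)$ for all $a\in\fp$, then $x=\xi=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) is clear from the above description. Let $(x,\xi)\in\Lambda\cap W_a^+$, and let $P_a$ be the parabolic subgroup with Lie algebra $\fg_a^{\geq}$. Then $\xi$ annihilates $\fg x+V_a^{\geq}$. This is the image of the differential at $(1,x)$ of the projective morphism
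\begin{equation}\label{collapse}
G\times^{P_a}V_a^{\geq}\longrightarrow V.
\end{equation}
Such covectors form an isotropic set \cite[8.3.11]{KS}, and there are only finitely many morphisms \eqref{collapse} up to isomorphism. This gives (ii). Finally, $(ax,x)\geq0\geq(a\xi,\xi)$, with equality only for $x=0$, respectively $\xi=0$. This gives (iii).
\end{proof}

\subsection{}
Sheaves have complex coefficients. All functors, including the section functors $\Gamma$ and $\Gamma_c$, are derived, and $\D$ is Verdier duality. We denote by $D_G(V)$ the bounded constructible equivariant derived category \cite{BL}. A \emph{simple sheaf} is a simple perverse object of $D_G(V)$. The \emph{constituents} of a complex are the composition factors of its perverse cohomology sheaves.

A constructible complex $A$ on $V$, equivariant or not, is called \emph{nilpotent} if its singular support $\ssu(A)$ lies in $\Lambda$. A complex is constant along the flow of a vector field exactly when its singular support annihilates this field \cite[5.4.5]{KS}. Both $\mu$ and the pairing $V\times V^*\to\C$ vanish on $\Lambda$. So a nilpotent complex $A$ is constant along the flows $e^{ta}$ for $a\in\fp$, it is conic, and $(-1)^*A\simeq A$.

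We will often use that $\Gamma_c$ of a constant complex vanishes on a half-open interval, and on any closed convex cone which is not a linear subspace.

\subsection{}
For $a\in\fp$, let $L_a$ be its centralizer in $G$. Let $Z_a$ be the largest central torus of $L_a$ acting trivially on $V^a$. Then $a\in\Lie Z_a$, so that $L_a$ is the centralizer and $V^a$ the fixed space of $Z_a$. We set
$$\oL_a=L_a/Z_a,\qquad d(a)=\dim V^a-\dim\oL_a.$$
Since $Z_a$ is connected, the simple sheaves on $V^a$ are the same for $L_a$ and for $\oL_a$.

Let $p:V_a^{\leq}\to V^a$ and $q:V_a^{\geq}\to V^a$ be the projections, and let $i:V_a^{\geq}\to V$ be the inclusion. Define $\Res_a:D_G(V)\to D_{L_a}(V^a)$ by
$$\Res_aA=p_!(A|_{V_a^{\leq}})\simeq q_*i^!A.$$
The isomorphism is Braden's theorem \cite{Br}; it shows that $\D\Res_a\simeq\Res_{-a}\D$. The functor $\Res_a$ has a left adjoint $\Ind_a$. Up to a shift, $\Ind_aB$ is the direct image under \eqref{collapse} of the complex determined by $q^*B$.

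These definitions also apply to any cocharacter of $G$. They only depend on the signs of the roots and weights at $a$, so $a$ can always be replaced by a cocharacter. Induction is transitive: for $b\in\fp\cap\Lie L_a$ and small $\varepsilon>0$, we have $\Ind_a\Ind_b\simeq\Ind_{a+\varepsilon b}$.

If $B$ is a simple sheaf, then $\Ind_aB$ is a direct sum of shifts of simple sheaves, which are said to \emph{occur} in it. This is the decomposition theorem, which holds for all simple perverse sheaves and projective morphisms by \cite{Mo}.

\subsection{}
For $A\in D_G(V)$, let $Y(A)=\ssu(A)\git G$, a closed subvariety of $W\git G$. Thus $A$ is nilpotent if and only if $Y(A)\subset\{0\}$. The natural morphism $\pi_a:W^a\git L_a\to W\git G$ is finite \cite{Lu2}. As it is homogeneous, $\pi_a^{-1}(0)=\{0\}$.

\begin{lemma}\label{supports}
For $A\in D_G(V)$ and $B\in D_{L_a}(V^a)$, we have:
\begin{itemize}
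\item[(i)] $\ssu(\Ind_aB)\subset K\cdot W_a^{\geq}$ and $Y(\Ind_aB)\subset\pi_a(Y(B))$,
\item[(ii)] $\ssu(\Res_aA)\subset\ssu(A)\cap W^a$, and hence $\pi_a(Y(\Res_aA))\subset Y(A)$.
\end{itemize}
In particular, induction and restriction preserve nilpotency.
\end{lemma}

\begin{proof}
By the estimates for proper direct and smooth inverse images \cite[5.4.4, 5.4.5]{KS}, every point of $\ssu(\Ind_aB)$ is $K$-conjugate to a point $w\in W_a^{\geq}$ whose component in $W^a$ lies in $\ssu(B)$. This component is in the closure of $Gw$, which proves (i).

For (ii), write $x=x^-+x^0+x^+$ and consider the box
$$\square=\{x\in V:\ |x^+|\leq\varepsilon,\ |x^-|<\varepsilon\}.$$
The flow of $a$ fibres both $\square\setminus V_a^{\leq}$ and $V_a^{\leq}\setminus\square$ into half-open intervals, on which $A$ is constant. Hence $\Res_aA$ is the direct image of $A\otimes\C_\square$ under $x\mapsto x^0$. This map is proper on the closure of $\square$.

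The covectors of $\ssu(\C_\square)$ at $x$ have the form $-\alpha x^++\beta x^-$ with $\alpha,\beta\geq0$. The nonzero ones are negative on the vector $ax$, whereas $\ssu(A)$ annihilates $ax$. So \cite[5.4.14]{KS} applies and gives
$$\ssu(A\otimes\C_\square)\subset\ssu(A)+\ssu(\C_\square).$$
A covector pulled back from $V^a$ also annihilates $ax$. If it belongs to this sum, it therefore belongs to $\ssu(A)$. Thus, for $(x^0,\xi)\in\ssu(\Res_aA)$, there are $x^\pm$ of norm at most $\varepsilon$ with $(x^-+x^0+x^+,\xi)\in\ssu(A)$. Now let $\varepsilon$ tend to zero.
\end{proof}

A simple sheaf $C$ is called \emph{cuspidal} if $\Res_aC=0$ for all nonzero $a\in\fp$. Then $\D C$ is cuspidal too. For sheaves on $V^a$, cuspidality will always refer to the group $\oL_a$.

\section{The nilpotent variety and the Fourier transform}

\subsection{}
Define $\rho:W\to\R$ by $\rho(x,y)=2(x,y)$, and set $\Omega=\{\rho\leq0\}$. The function $\rho$ is $G$-invariant. The Fourier--Sato transform of a conic complex $A$ is
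$$A^\wedge=\mathrm{pr}_{2!}\big((\mathrm{pr}_1^*A)_\Omega\big).$$
On constructible conic complexes, $A\mapsto A^\wedge[n]$ is an equivalence which preserves perversity \cite[10.3.18]{KS}. It acts on singular supports by $(x,\xi)\mapsto(\xi,-x)$ \cite[5.5.5]{KS}, so it preserves nilpotency.

For $a\in\fp$, let $Q_a=\{w\in W:(aw,w)\leq0\}$. It contains $W_a^{\leq}$.

\begin{lemma}\label{flow}
If a complex $F$ on $W$ is constant along the flow of $a$, then the restriction $\Gamma_c(Q_a,F)\to\Gamma_c(W_a^{\leq},F)$ is an isomorphism.
\end{lemma}

\begin{proof}
For $w\notin W_a^{\leq}$, the function $t\mapsto(ae^{ta}w,e^{ta}w)$ has positive derivative and tends to $+\infty$. So the flow identifies $Q_a\setminus W_a^{\leq}$ with the product of $(-\infty,0]$ and $\{w\notin W_a^{\leq}:(aw,w)=0\}$.
\end{proof}

\subsection{}
We fix nilpotent complexes $A$ and $B$ on $V$, not necessarily equivariant. Let $j$ be the inclusion of $\{\rho<0\}$ in $W$, and set
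$$E=A\boxtimes B,\qquad E'=j_*j^*E,\qquad M=(\Gamma_{\{\rho\geq0\}}E)_\Omega.$$
There is a distinguished triangle $M\to E_\Omega\to E'$. Its terms are conic and constant along the flows of all $a\in\fp$. Let $\Delta=\{(x,-x):x\in V\}$.

\begin{lemma}\label{key}
With this notation, we have:
\begin{itemize}
\item[(i)] $M$ is supported in $\ssu(A)$,
\item[(ii)] the stalk $M_0$ is naturally isomorphic to $\Gamma_c(\Delta,E)$,
\item[(iii)] $\Gamma_c(Q_a,E')=0$ for all $a\in\fp$.
\end{itemize}
\end{lemma}

\begin{proof}
If the stalk of $M$ at $w=(x,y)$ is nonzero, then $\rho(w)=0$ and $d\rho(w)=2(y,x)$ lies in $\ssu(E)\subset\ssu(A)\times\ssu(B)$. This proves (i).

For the other parts, recall that for a conic complex $F$ on a vector space, $\Gamma(F)$ is the stalk and $\Gamma_c(F)$ the costalk at the origin \cite[3.7.5]{KS}. Since $\Delta\cap\{\rho\geq0\}=\{0\}$, restriction to $\Delta$ defines a natural map
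$$M_0=\Gamma_{\{\rho\geq0\}}(W,E)\longrightarrow\Gamma_{\{0\}}(\Delta,E|_\Delta)=\Gamma_c(\Delta,E).$$
It is an isomorphism provided that $\Gamma(\{\rho<0\},E)\to\Gamma(\Delta\setminus0,E)$ is one. On the unit sphere, $\rho$ has minimum $-1$, attained exactly along $\Delta$. By the microlocal Morse lemma \cite[5.4.17, 5.4.19]{KS}, it suffices to show that the differential of $\rho/|w|^2$ avoids $\Lambda\times\Lambda$ at every unit vector $w=(x,y)$ with $c=\rho(w)\in(-1,0)$.

This differential is $2(y-cx,x-cy)$. Suppose that $(x,y-cx)$ and $(y,x-cy)$ both lie in $\Lambda$. The moment map equations give
$$c\,(ax,x)=(ax,y)=c\,(ay,y)\qquad\mbox{for all }a\in\fp.$$
For $\xi=y-cx$, it follows that $(a\xi,\xi)=(1-c^2)(ax,x)$ for all $a$. By Lemma \ref{lambda} (iii), $x=\xi=0$. So $w=0$, a contradiction, and (ii) is proved.

For (iii), Lemma \ref{flow} reduces us to showing that $\Gamma_c(W_a^{\leq},E')=0$. This means that
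$$\Gamma(W,E')\longrightarrow\Gamma(W_a^{\leq}\setminus0,E')$$
is an isomorphism. As $\rho$ vanishes on $W_a^+$, the definition of $E'$ gives $\Gamma(W,E')=\Gamma(W\setminus W_a^+,E')$. Consider $h(w)=|w^+|^2/|w|^2$, where $w^+$ is the component in $W_a^+$. Where $0<h<1$, the derivative of $h$ along the flow of $a$ is positive, so that $\pm dh\notin\ssu(E')$. The Morse lemma on the unit sphere gives $\Gamma(\{h<1\},E')\simeq\Gamma(\{h=0\},E')$, as required.
\end{proof}

The equation $y=cx+\xi$, with $(x,\xi)\in\Lambda$, is the Hermitian form of the twisted projection of \cite{CR}. The dual of (ii) reads
$$\Gamma_c(V,A\otimes B)^*\simeq\Gamma_c(V,(\D A)^\wedge\otimes\D B).$$
This is a sheaf analogue of the formula \cite[1.2.10]{L3} for the adjoint of the bar automorphism, on which the computation in \cite{CR} is based.

\subsection{}
We now let $a$ vary. Consider the subsets
$$X=\{(a,w):w\in W_a^{\leq}\}\ \subset\ X'=\{(a,w):w\in Q_a\}$$
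of $\fp\times W$. Both are closed; for $X$, this holds because the positive part of a self-adjoint operator depends continuously on the operator. Define $\cT(A)$ by pulling $A$ back to $X\cap(\fp\times\Omega)$ under $(a,x,y)\mapsto x$, and taking the direct image with proper supports under $(a,x,y)\mapsto y$. Restriction to $a=0$ gives a morphism
$$u:\cT(A)\longrightarrow A^\wedge.$$

\begin{theorem}\label{duality}
Let $A\in D_G(V)$ be nilpotent. Then the following hold in the non-equivariant derived category:
\begin{itemize}
\item[(i)] the cone of $u$ is a finite iterated extension of shifts of the complexes $\Ind_a((\Res_aA)^\wedge)$ with $a\neq0$,
\item[(ii)] $\cT(A)\simeq A[-g]$,
\item[(iii)] $u$ is an isomorphism if and only if $\Res_aA=0$ for all $a\neq0$.
\end{itemize}
\end{theorem}

\begin{proof}
Decompose a closed Weyl chamber in $\fp$ into finitely many relatively open polyhedral cones $\sigma$, one of which is $\{0\}$, such that all roots and weights have constant sign on each cone. Then $\fp$ is stratified by the sets $K\sigma\simeq\sigma\times G/P_a$, where $a\in\sigma$. The part of $X\cap(\fp\times\Omega)$ over $K\sigma$ is
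$$\sigma\times\Big(G\times^{P_a}\{(x,y)\in V_a^{\leq}\times V_a^{\geq}:(x^0,y^0)\leq0\}\Big).$$
Here $G$ acts on $y$ as usual, and on $x$ through the Cartan involution. Integrating over $x$ gives $q^*((\Res_aA)^\wedge)$. So this stratum contributes a shift of $\Ind_a((\Res_aA)^\wedge)$ to $\cT(A)$. This proves (i). By Lemma \ref{supports}, it also shows that $\cT(A)$ is constructible and nilpotent.

Let $B$ be any nilpotent complex, and pull back $E_\Omega$ and $M$ to $\fp\times W$. We have isomorphisms, natural in $B$,
\begin{equation}\label{chain}
\Gamma_c(V,\cT(A)\otimes B)\simeq\Gamma_c(X,E_\Omega)\simeq\Gamma_c(X',E_\Omega)\simeq\Gamma_c(X',M).
\end{equation}
The first is the projection formula. The other two follow from Lemma \ref{flow} and Lemma \ref{key} (iii), applied to each fibre over $\fp$.

Now project $X'$ to $W$. Over a nonzero $w\in\Lambda$, the fibre is a closed half-space of $\fp$, by Lemma \ref{lambda} (iii). Over $w=0$, it is $\fp$. By Lemma \ref{key} (i) and (ii), the last term of \eqref{chain} is therefore
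$$M_0[-g]\simeq\Gamma_c(V,(-1)^*A\otimes B)[-g].$$
The dual of $H^0_c(V,F\otimes B)$ is $\Hom(B,\D F)$. Yoneda's lemma in the category of nilpotent complexes thus gives $\cT(A)\simeq(-1)^*A[-g]\simeq A[-g]$, which is (ii).

One implication in (iii) follows from (i). For the other, fix $a\neq0$ and $y^0\in V^a$, and apply the functor $\Gamma_c(y^0+V_a^+,-)$ to $u$. For $x\notin V_a^{\leq}$, the inequality $(x,y)\leq0$ cuts out a closed half-space of $y^0+V_a^+$. Hence the target restricts isomorphically to $\Gamma_c(\Omega_0,\mathrm{pr}_1^*A)$, where
$$\Omega_0=\Omega\cap\big(V_a^{\leq}\times(y^0+V_a^+)\big).$$
This is a shift of the stalk of $(\Res_aA)^\wedge$ at $y^0$. The map to it factors through restriction to the closed subset $\R_{\geq0}\,a\times\Omega_0$ of $X$, on which $\Gamma_c$ vanishes. If $u$ is an isomorphism, all these stalks are therefore zero, and $\Res_aA=0$.\end{proof}

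\begin{corollary}\label{dichotomy}
Let $A$ be a nilpotent simple sheaf. If $A$ is cuspidal, then $n=g$. Otherwise, $A$ occurs in $\Ind_aA_1$ for some $a\neq0$ and some nilpotent simple sheaf $A_1$ on $V^a$.
\end{corollary}

\begin{proof}
The source and the target of $u$ are simple perverse sheaves, placed in degrees $g$ and $n$. If $A$ is cuspidal, then $u$ is an isomorphism, and $n=g$. If not, $u$ is not an isomorphism, so it vanishes on perverse cohomology. Then $A$ is a constituent of the cone of $u$, and Theorem \ref{duality} (i) applies.
\end{proof}

\section{Cuspidal sheaves and the classification of nilpotent sheaves}

\subsection{}
No condition on singular supports is imposed in the following proposition.

\begin{proposition}\label{clean}
Let $C$ be a cuspidal simple sheaf on $V$.
\begin{itemize}
\item[(i)] For every perverse $B\in D_G(V)$, the groups $\Ext_G^k(C,B)$ and $\Ext_G^k(B,C)$ vanish for $k>n-g$. In particular, $n\geq g$.
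\item[(ii)] If $n=g$, there is an orbit $j:O\to V$ with an irreducible equivariant local system $\mathcal E$ such that
$$C\simeq j_!\mathcal E[\dim O]\simeq j_*\mathcal E[\dim O].$$
The stabilizers of the points of $O$ have unipotent identity component.
\end{itemize}
\end{proposition}

\begin{proof}
Let $T$ be a maximal torus and $a$ a nonzero cocharacter of $T$. Let $e_a\in H_T^*(\mathrm{pt})$ be the product of the weights of $V/V^a$. This Euler class vanishes on $V\setminus V^a$, so it acts by zero on all objects of $D_T(V\setminus V^a)$. The triangle
$$p_!(C|_{V_a^{\leq}\setminus V^a})\longrightarrow\Res_aC=0\longrightarrow C|_{V^a}$$
shows that it acts by zero on $C|_{V^a}$ as well. Hence $e_a^2$ acts by zero on $C$ in $D_T(V)$.

For each nonzero $t\in\Lie T$, there is a nonzero cocharacter $a$ at which exactly the same weights of $V$ vanish as at $t$. Then $e_a(t)\neq0$. So the $e_a^2$ generate an ideal of finite codimension. The $H_T^*(\mathrm{pt})$-module $\Ext_T^*(C,B)$ is finitely generated, and is thus finite dimensional. The same holds for its space of Weyl group invariants $\Ext_G^*(C,B)$.

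The Leray spectral sequence of $V\to[V/G]$ reads
$$\Ext_G^k(C,B)\otimes H^l(G)\Longrightarrow\Ext^{k+l}(C,B),$$
and the top degree of $H^*(G)=H^*(K)$ is $g$. If $k$ is maximal with $\Ext_G^k(C,B)\neq0$, the term in position $(k,g)$ survives, so that $\Ext^{k+g}(C,B)\neq0$. By the Riemann--Hilbert correspondence, this is an extension group of two modules over the $n$-th Weyl algebra, which has global dimension $n$ \cite{Ro}. Hence $k+g\leq n$. The argument for $\Ext_G^*(B,C)$ is the same, and (i) follows.

Suppose that $n=g$. By (i), $C$ is orthogonal on both sides to every object of $D_G(V)$ not having $C$ as a constituent. Let $\iota$ be the inclusion of a proper closed $G$-stable subset of the support of $C$. Then the adjunction maps $C\to\iota_*\iota^*C$ and $\iota_*\iota^!C\to C$ vanish, so $\iota^*C=\iota^!C=0$. It follows that any orbit $O=Gx$ on which $C$ is nonzero is dense in the support. Taking for $\iota$ the inclusion of the boundary of $O$ gives the two isomorphisms. Finally, $\Ext_G^*(C,C)=\C$ contains $H_{G_x}^*(\mathrm{pt})$, so $G_x$ contains no nontrivial torus.
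\end{proof}

\subsection{}
We call $(a,C)$ a \emph{cuspidal datum} if $a\in\fp$ and $C$ is a nilpotent cuspidal simple sheaf on $V^a$. By Corollary \ref{dichotomy}, this forces $d(a)=0$. So $C$ is a clean local system on one orbit, as in Proposition \ref{clean} (ii). We will see in Corollary \ref{numerical} that, conversely, $d(a)=0$ makes every cuspidal sheaf on $V^a$ nilpotent.

\begin{theorem}\label{springer}
Let $V$ be any representation of $G$.
\begin{itemize}
\item[(i)] A simple sheaf is nilpotent if and only if it occurs in $\Ind_aC$ for a cuspidal datum $(a,C)$. There are only finitely many such sheaves.
\item[(ii)] If $(a,C)$ and $(b,C')$ are cuspidal data and $\Ext_G^*(\Ind_aC,\Ind_bC')\neq0$, then the pairs $(Z_a,C)$ and $(Z_b,C')$ are conjugate.
\end{itemize}
Thus the category of nilpotent objects of $D_G(V)$ is a finite direct sum of subcategories indexed by the conjugacy classes of pairs $(Z_a,C)$.
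\end{theorem}

\begin{proof}
The complexes $\Ind_aC$ are nilpotent by Lemma \ref{supports}. The converse follows by induction on $\dim G$ from Corollary \ref{dichotomy} and transitivity, since $\dim\oL_a<\dim G$ for $a\neq0$.

There are finitely many functors $\Ind_a$ up to conjugacy. By Lemma \ref{lambda} (ii), the conormal bundle of the orbit carrying $C$ is dense in a component of the nilpotent variety of $V^a$. So there are finitely many such orbits, and each has finitely many irreducible equivariant local systems. This proves (i).

For (ii), adjunction gives $\Ext_{L_a}^*(C,\Res_a\Ind_bC')\neq0$. The partition of $G/P_b$ into $P_{-a}$-orbits filters $\Res_a\Ind_bC'$. Choose a piece $F$ with $\Ext_{L_a}^*(C,F)\neq0$. After conjugating $(b,C')$, we can assume that $a$ and $b$ commute and that $F$ comes from the orbit of the base point. Then $F$ is a direct image with proper supports under
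$$P_{-a}\times^{P_{-a}\cap P_b}(V_a^{\leq}\cap V_b^{\geq})\longrightarrow L_a\times^{L_a\cap P_b}(V^a\cap V_b^{\geq})\longrightarrow V^a.$$
The fibre of the first map over $(1,y)$ is the product of an affine space with $y'+(V_a^-\cap V^b)$, where $y'$ is the component of $y$ in $V^b$. It contributes a shift of the stalk of $\Res_aC'$ at $y'$. As $C'$ is cuspidal and $F\neq0$, we find $a\in\Lie Z_b$, and hence $Z_a\subset Z_b$.

Verdier duality exchanges the roles of the two data and gives $\dim Z_b\leq\dim Z_a$. Therefore $Z_a=Z_b$, and $F$ is a shift of $C'$. The spectral sequence from $\Ext_{\oL_a}^*(C,C')\otimes H_{Z_a}^*(\mathrm{pt})$ to $\Ext_{L_a}^*(C,C')$ shows that $\Ext_{\oL_a}^*(C,C')\neq0$. By Proposition \ref{clean} (i), $C\simeq C'$.
\end{proof}

\begin{corollary}\label{connected}
Suppose that all points of $V$ have connected stabilizer. Then the nilpotent simple sheaves are those which occur in $\Ind_a\C$ for some $a$ such that $L_a$ is a torus and $V^a=0$.
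\end{corollary}

\begin{proof}
Let $(a,C)$ be a cuspidal datum. The stabilizers in $L_a$ of points of $V^a$ are centralizers of tori in connected groups, so they are connected. Hence $C$ is a shift of $j_!\C_O$, for an orbit $O$ in the nullcone. If $\oL_a$ is nontrivial, it has a cocharacter $b\neq0$ such that $O$ meets $(V^a)_b^-$. The stalk of $\Res_bC$ at $0$ is then a shift of $\Gamma_c(O\cap(V^a)_b^-,\C)\neq0$, a contradiction. So $\oL_a$ is trivial, and $V^a=0$ because $d(a)=0$.
\end{proof}

For a quiver without loops, these complexes $\Ind_a\C$ are the ones which define the canonical basis in \cite{L2}.

\subsection{}
The classification is compatible with stability conditions. Let $\chi\in\fp^*$ be the differential of a nontrivial character of $G$. A point of $W$ is \emph{$\chi$-unstable} if it lies in $W_a^{\geq}$ for some $a\in\fp$ with $\chi(a)<0$.

\begin{proposition}\label{unstable}
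Let $A$ be a nilpotent simple sheaf. All points of $\ssu(A)$ are $\chi$-unstable if and only if $A$ occurs in $\Ind_aC$ for a cuspidal datum with $\chi(a)<0$.
\end{proposition}

\begin{proof}
The condition is sufficient by Lemma \ref{supports} (i). For the converse, choose the cones $\sigma$ so that $\chi$ has constant sign on each of them. Define $\cT'(A)$ like $\cT(A)$, using only those $a$ with $\chi(a)\geq0$. This complex is nilpotent, and as in \eqref{chain},
$$\Gamma_c(V,\cT'(A)\otimes B)\simeq\Gamma_c(X'\cap\{\chi\geq0\},M).$$
The fibre over $w\in W$ is now the cone $\{a:\chi(a)\geq0,\ (aw,w)\leq0\}$. It is a linear subspace only if $a\mapsto(aw,w)$ is a positive multiple of $\chi$, which is impossible for unstable $w$. So the right hand side vanishes. Taking $B=\D\cT'(A)$ gives $\cT'(A)=0$.

Hence $A[-g]\simeq\cT(A)$ is an iterated extension of shifts of complexes $\Ind_a((\Res_aA)^\wedge)$ with $\chi(a)<0$. We conclude by Theorem \ref{springer} for $V^a$ and transitivity.
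\end{proof}

\section{Slices in the cotangent bundle and the induction theorem}

\subsection{}
In this section, $V^*$ is kept distinct from $V$. We fix an arbitrary simple sheaf $A$ and an irreducible component $Y_1$ of $Y(A)$. Consider the closed orbits in $\ssu(A)$ whose image lies in $Y_1$ and in no other component. Among these, choose an orbit $Gw_0$ with stabilizer of minimal dimension, and write $w_0=(x_0,\xi_0)$. The stabilizer $G_{w_0}$ is reductive. Let $H$ be its identity component and $\fh$ its Lie algebra.

Since $\mu(w_0)=0$, the space $\fg x_0$ is annihilated by $\fg_{x_0}\xi_0$. So we can choose $G_{w_0}$-stable decompositions
$$\fg=\fh\oplus\fm_1\oplus\fm_2,\qquad V=V_1\oplus V_2\oplus U,$$
such that
$$\fh\oplus\fm_1=\fg_{x_0},\qquad V_2=\fg x_0,\qquad V_2\oplus U=(\fg_{x_0}\xi_0)^\perp.$$
Then $V_2\simeq\fm_2$ and $V_1^*=\fg_{x_0}\xi_0\simeq\fm_1$. We further decompose the $H$-module $U$ as $U^H\oplus U'$. Counting dimensions gives
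\begin{equation}\label{dimension}
n-g=\dim U^H+\dim U'-\dim H.
\end{equation}
The space $S=(V_1\oplus U)\times(V_2^*\oplus U^*)$ is a complement of $\fg w_0$ in $W$. Let $\mathcal N$ be its nullcone for $H$, and set
$$\Sigma=\{z\in S:w_0+z\in\ssu(A)\}.$$

\begin{lemma}\label{slice}
Near the origin, $\Sigma$ is contained in $S^H+\mathcal N$. Moreover, $\dim Y_1=\dim U^H$.
\end{lemma}

\begin{proof}
Let $z\in\Sigma$ be near $0$, and let $Hz'$ be the closed orbit in the closure of $Hz$. By Luna's slice theorem \cite{Lu1}, the point $w_0+z'$ of $\ssu(A)$ has a closed $G$-orbit, and its stabilizer is contained in $G_{w_0}$. Its image in $Y(A)$ is near that of $w_0$. By minimality, $z'\in S^H$, and the first assertion follows. Thus, near $0$, the projection to $S^H$ identifies $\Sigma\git H$ with $\Sigma^H$. The slice theorem now gives $\dim_0\Sigma^H=\dim Y_1$.

Let $N\subset S$ be the kernel of the differential of $\mu$ at $w_0$. It is a complement of the isotropic space $\fg w_0$ in its symplectic orthogonal. So $N$ is symplectic, and $W\simeq N\oplus T^*(\fg/\fh)$ as $H$-modules. Hence $N\simeq T^*U$ as an $H$-module, and then also as a symplectic $H$-module, since $H$ is reductive.

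The variety $\Sigma^H$ is isotropic, because $\ssu(A)$ is Lagrangian. Its tangent cone at $0$ is thus an isotropic subvariety of $N^H$. This gives $\dim_0\Sigma^H\leq\dim U^H$.

On the other hand, $\dim_0\Sigma=n-\dim G/H=\dim U$. The fibre of $\Sigma\to\Sigma^H$ over $0$ lies in $\mathcal N$, and the moment map of $H$ vanishes on it. So its tangent cone lies in the nilpotent variety of $U'$, and has dimension at most $\dim U'$ by Lemma \ref{lambda} (ii). This gives $\dim_0\Sigma^H\geq\dim U-\dim U'=\dim U^H$.
\end{proof}

\subsection{}
To pass from sheaves on $V$ to sheaves on $U$, we use the Verdier specialization $\nu_x$ at a point $x\in V$. It is the functor of nearby cycles for the family $(v,s)\mapsto x+sv$, and it takes values in conic complexes on $V$. We need three known properties.
\begin{itemize}
\item[(a)] The functor $\nu_x$ is exact for the perverse $t$-structure \cite[10.3.19]{KS}.
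\item[(b)] The set $\ssu(\nu_xB)$ is contained in the normal cone of $\ssu(B)$ along $T_x^*V$ \cite[6.4.1]{KS}. This cone consists of the limits of $((x_k-x)/s_k,\xi_k)$, for $(x_k,\xi_k)\in\ssu(B)$ and $s_k\to0$. For perverse $B$, equality holds, because the characteristic cycle of $\nu_xB$ is the specialization of that of $B$ to the normal cone \cite{Gi}.
\item[(c)] If a cocharacter $a$ fixes $x$, then $\Res_a$ commutes with $\nu_x$, as hyperbolic restriction commutes with nearby cycles \cite{Ri}. Up to a shift, it also commutes with the Fourier--Sato transform from $V$ to $V^*$ \cite[3.7.14]{KS}.
\end{itemize}
These functors and isomorphisms are compatible with smooth base change. They are therefore defined on the equivariant categories for subgroups fixing $x$ and, in (c), centralizing $a$.

\begin{proposition}\label{functor}
There is a $t$-exact functor $\Phi:D_G(V)\to D_H(U)$ with the following properties:
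\begin{itemize}
\item[(i)] if $a$ is a cocharacter of $H$ and $f$ is a morphism with $\Res_af=0$, then $\Res_a\Phi f=0$,
\item[(ii)] $\Phi A\neq0$,
\item[(iii)] $\ssu(\Phi A)\subset T^*U^H\times\Lambda'$, where $\Lambda'$ is the nilpotent variety of the $H$-module $U'$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Psi:D_G(V)\to D_H(V)$ be obtained by applying in turn $\nu_{x_0}$, the Fourier--Sato transform, $\nu_{\xi_0}$, and the inverse transform. This functor is $t$-exact. Since $w_0\in\ssu(A)$, the equality in (b), used twice, gives $\Psi A\neq0$.

Let $B\in D_G(V)$. By (b) and a diagonal argument, every point of $\ssu(\Psi B)$ has the form
\begin{equation}\label{limit}
(x,\xi)=\lim_k\Big(\frac{x_k-x_0}{s_k},\frac{\xi_k-\xi_0}{t_k}\Big),
\end{equation}
with $(x_k,\xi_k)\in\ssu(B)$, $t_k\to0$ and $s_k/t_k\to0$. For $v\in\fg$, the moment map equation reads
$$\langle vx_0,\xi_k-\xi_0\rangle+\langle v(x_k-x_0),\xi_k\rangle=0.$$
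Dividing by $t_k$, we see that $\xi$ annihilates $V_2$. Taking $v\in\fg_{x_0}$ and dividing by $s_k$, we see that $x\in V_2\oplus U$. Thus $\Psi B$ is supported on $V_2\oplus U$ and constant along $V_2$. So we can write, functorially,
$$\Psi B\simeq\C_{\{0\}}\boxtimes\C_{V_2}[\dim V_2]\boxtimes\Phi B.$$
The functor $\Phi$ defined in this way is $t$-exact and satisfies (ii). Since $\Res_a$ is compatible with external products, (i) follows from (c).

For (iii), consider \eqref{limit} with $B=A$. By the inverse function theorem, we can write
$$(x_k,\xi_k)=e^{v_k}e^{v_k'}\big(w_0+(y_k,\eta_k)\big),$$
where $v_k\in\fm_2$, $v_k'\in\fm_1$ and $(y_k,\eta_k)\in\Sigma$ are all $O(t_k)$. As $v_k'x_0=0$, we have
$$x_k-x_0=v_kx_0+y_k+O(t_k)\,(|v_k|+|y_k|).$$
Hence $v_k$ and $y_k$ are $O(s_k)$. It follows that
$$\xi_k-\xi_0=v_k'\xi_0+\eta_k+o(t_k).$$
Therefore $(y_k/s_k,\eta_k/t_k)$ converges to the projection of $(x,\xi)$ to $S$ along $V_2\times V_1^*$. By the previous paragraph, this projection is the component of $(x,\xi)$ in $T^*U$.

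The set $S^H+\mathcal N$ is closed, and it is stable under rescaling the two factors of $S$ separately. By Lemma \ref{slice}, it contains this component. As the moment map of $H$ vanishes on $\ssu(\Phi A)$, (iii) follows.
\end{proof}

\subsection{}
We can now apply the classification of section 4 to the slice.

\begin{proposition}\label{step}
If $\dim Y_1\neq n-g$, then $A$ is a constituent of $\Ind_a\Res_aA$ for some $a\neq0$.
\end{proposition}

\begin{proof}
Let $F$ be a simple subobject of $\Phi A$. By Proposition \ref{functor} (iii) and $H$-equivariance, the projection of $\ssu(F)$ to $T^*U^H$ equals $\ssu(F)\cap T^*U^H$. So it is closed, conic and isotropic. Thus $\ssu(F)$ lies in a product of two conic isotropic varieties, and $F$ is constructible for a product stratification of $U^H\times U'$ \cite[8.4.1]{KS}. An irreducible complex local system on a product is an external product. Hence $F\simeq F_1\boxtimes F'$, where $F'$ is an $H$-equivariant nilpotent simple sheaf on $U'$.

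By \eqref{dimension} and Lemma \ref{slice}, our hypothesis means that $\dim U'\neq\dim H$. By Corollary \ref{dichotomy}, $F'$ occurs in a complex induced along a nonzero cocharacter $a$ of $H$. Consequently, $F$ is a direct summand of an object $\Ind_aF''$ of $D_H(U)$.

For this $a$, complete the counit of the adjunction in $D_G(V)$ to a triangle
$$\Ind_a\Res_aA\longrightarrow A\stackrel{f}{\longrightarrow}B.$$
After applying $\Res_a$, the counit becomes a split epimorphism. So $\Res_af=0$, and hence $\Res_a\Phi f=0$. By adjunction for $H$, the composite of $\Phi f$ with any morphism $\Ind_aF''\to\Phi A$ vanishes. In particular, $\Phi f$ vanishes on the subobject $F$.

Since $\Phi$ is $t$-exact, ${}^pH^0(f)$ cannot be injective. It is therefore zero, and $A$ is a quotient of ${}^pH^0(\Ind_a\Res_aA)$.
\end{proof}

This leads to the main result.

\begin{theorem}\label{main}
Let $V$ be a representation of a connected complex reductive group $G$, and let $A$ be a simple $G$-equivariant perverse sheaf on $V$. Then there exist $a\in\fp$ and a simple $L_a$-equivariant perverse sheaf $A_0$ on $V^a$ such that:
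\begin{itemize}
\item[(i)] a shift of $A$ is a direct summand of $\Ind_aA_0$,
\item[(ii)] the finite morphism $\pi_a$ maps $\ssu(A_0)\git L_a$ onto $\ssu(A)\git G$,
\item[(iii)] every irreducible component of these two varieties has dimension
$$d(a)=\dim V^a-\dim L_a/Z_a.$$
\end{itemize}
\end{theorem}

\begin{proof}
We use induction on $\dim G$. Replacing $G$ by $G/Z_0$, we can assume that $d(0)=n-g$. If all components of $Y(A)$ have this dimension, we take $a=0$ and $A_0=A$.

Otherwise, Proposition \ref{step} gives some $b\neq0$ and a constituent $A_1$ of $\Res_bA$ such that $A$ occurs in $\Ind_bA_1$. After conjugation, $b\in\fp$. The two parts of Lemma \ref{supports} show that $Y(A)=\pi_b(Y(A_1))$. Since $\dim\oL_b<\dim G$, the theorem holds for $A_1$. It follows for $A$ by transitivity of induction and finiteness of $\pi_b$.
\end{proof}

In particular, $\ssu(A)\git G$ is always equidimensional, and its dimension belongs to a finite list read off from the roots of $G$ and the weights of $V$. For cuspidal sheaves, we obtain the criterion announced in section 4.

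\begin{corollary}\label{numerical}
If $C$ is a cuspidal simple sheaf on $V$, then $\ssu(C)\git G$ has pure dimension $\dim V-\dim G$. The sheaf $C$ is nilpotent if and only if $\dim V=\dim G$.
\end{corollary}

\begin{proof}
The first assertion follows from Proposition \ref{step}. It remains to show that $Y(C)=\{0\}$ if $Y(C)$ is finite. In that case, each point of $Y(C)$ is fixed under rescaling the cotangent fibres. So it is the image of some $w_0=(x_0,0)$ with $Gx_0$ closed. Lemma \ref{slice} gives $(V/\fg x_0)^H\simeq U^H=0$, so that $x_0\in\fg x_0$. Then all homogeneous invariants of positive degree vanish at $x_0$. As the orbit is closed, $x_0=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} J.~Bernstein, V.~Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.

\bibitem{BeLo} R.~Bezrukavnikov, I.~Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. 223 (2021); arXiv:1309.1716.

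\bibitem{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem{CR} P.~Caldero, M.~Reineke, \emph{The bar automorphism in quantum groups and geometry of quiver representations}, arXiv:math/0406211.

\bibitem{DL} P.~Deligne, G.~Lusztig, \emph{Duality for representations of a reductive group over a finite field}, J. Algebra 74 (1982).

\bibitem{EM} S.~Evens, I.~Mirkovi\'c, \emph{Fourier transform and the Iwahori--Matsumoto involution}, Duke Math. J. 86 (1997).

\bibitem{FLX} J.~Fang, Y.~Lan, J.~Xiao, \emph{On singular supports of Lusztig's perverse sheaves}, arXiv:2401.02770.

\bibitem{Gi} V.~Ginzburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).

\bibitem{Gu} S.~Gunningham, \emph{Generalized Springer theory for $D$-modules on a reductive Lie algebra}, Selecta Math. 24 (2018).

\bibitem{He} L.~Hennecart, \emph{Microlocal characterization of Lusztig sheaves for affine quivers and $g$-loops quivers}, arXiv:2006.12780.

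\bibitem{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{Lu1} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem{Lu2} D.~Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).

\bibitem{L1} G.~Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. 75 (1984).

\bibitem{L2} G.~Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991).

\bibitem{L3} G.~Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.

\bibitem{LY} G.~Lusztig, Z.~Yun, \emph{$\mathbf Z/m$-graded Lie algebras and perverse sheaves, I}, Represent. Theory 21 (2017).

\bibitem{Mi} I.~Mirkovi\'c, \emph{Character sheaves on reductive Lie algebras}, Mosc. Math. J. 4 (2004).

\bibitem{Mo} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I, II}, Mem. Amer. Math. Soc. 185 (2007).

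\bibitem{Ri} T.~Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem{Ro} J.-E.~Roos, \emph{D\'etermination de la dimension homologique globale des alg\`ebres de Weyl}, C. R. Acad. Sci. Paris 274 (1972).

\bibitem{VdB} M.~Van den Bergh, \emph{Cohen--Macaulayness of modules of covariants}, Invent. Math. 106 (1991).

\bibitem{We} B.~Webster, \emph{On generalized category $\mathcal O$ for a quiver variety}, Math. Ann. 368 (2017); arXiv:1409.4461.

\end{thebibliography}

\end{document}
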